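\documentclass[aps,onecolumn,floatfix]{revtex4-2}
\usepackage[british]{babel}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,hyperref}
\DeclareMathOperator{\dw}{dw}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Exact Larkin length and roughness crossover of domain walls in the 2-dimensional random bond Ising model at weak disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the roughness of a domain wall in the square-lattice random bond Ising model in the limit of weak disorder, at every temperature below the critical one. Overhangs and pockets of reversed spins are fully included. For reduced coupling $K=\beta J$ and relative bond disorder $\Delta$ the Larkin length is $L_c=\tanh^5(2K)/[(2K\Delta)^4(\sinh 2K-1)]$. We prove that a wall with pinned ends and height proportional to $L_c$ converges to the continuum directed random polymer. Its disorder-averaged structure factor converges to a universal function of the height over $L_c$, with an exact prefactor. We compute the leading disorder correction for each mode and, for heights large compared with $L_c$, the amplitude of the roughness with exponent $2/3$.
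\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}
A domain wall in a thin magnetic film is deformed by thermal noise and by impurities, and its static roughness controls how it creeps under a weak field~\cite{Lem}. The simplest microscopic description is the two-dimensional random bond Ising model (RBIM). Its walls are expected to wander with exponent $\zeta_{\rm T}=1/2$ on short scales and $\zeta_{\rm RB}=2/3$ on long scales~\cite{HH}. The two regimes meet at the Larkin length $L_c$. For an elastic line, scaling arguments give $L_c$ in terms of an effective stiffness and an effective disorder strength~\cite{NSV,ALG}.

Keesman and Overbeeke~\cite{KO} studied this crossover in the spin model with a weighed-loop algorithm. They proposed an interpolation formula for the structure factor without disorder and extracted $L_c$ from three-parameter fits. They left open how $L_c$ depends on temperature and disorder.

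Rigorous results cover two neighbouring problems. Without disorder the magnetisation profile is known exactly~\cite{AR}, and the wall converges to a Brownian bridge at all $T<T_c$~\cite{GI}. For a \emph{directed} random walk in a weak random potential, Alberts, Khanin and Quastel~\cite{AKQ1,AKQ2} showed that the crossover is described by the continuum directed random polymer. Their result has been extended to other models with a multilinear partition function~\cite{CSZ} and, by Parekh~\cite{Par}, to potentials with finite-range correlations. The exponent $2/3$ of the continuum polymer is now proved~\cite{DZ,Wu}. For the RBIM itself a scaling limit of the interface has been announced at the critical point~\cite{SLE}. Below $T_c$, however, the passage from the spin model to a polymer (see~\cite{HH,Zyg}) has to our knowledge remained heuristic. The wall is not directed, and through the bulk fluctuations its weight depends nonlinearly on every bond of the sample.

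Here we prove that passage for all $T<T_c$ and obtain the constants exactly. Section~\ref{sec:2} defines the model and states the result. Section~\ref{sec:3} expands the weight of a wall in the disorder and derives the properties of this expansion. Section~\ref{sec:4} completes the proof, first without and then with disorder, and analyses the scaling function. Section~\ref{sec:5} compares with Ref.~\cite{KO} and says what remains open.

\section{Model and Theory}\label{sec:2}
Spins $\sigma_{lh}=\pm1$ sit at the points $(l+\frac12,h+\frac12)$ with $l\in\mathbb Z$ and $0\le h\le H$. The Hamiltonian is
\begin{align}
\mathcal H=-\sum_{e=\langle ij\rangle}J(1+\Delta\omega_e)\,\sigma_i\sigma_j\,,
\end{align}
where the $\omega_e$ are independent with a fixed bounded distribution of mean $0$ and variance $1$. Reference~\cite{KO} uses $\omega_e=\pm1$. We create a wall by fixing the rows $h=0$ and $h=H$ to $+1$ for $l<0$ and to $-1$ for $l\ge0$. The strip is the limit of wide rectangles with plus spins on the left side and minus spins on the right. Let $G$ be the ratio of this partition function to the one with all boundary spins plus. We write $\langle\cdot\rangle$ for the thermal average and $\E$ for the disorder average.

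We set $K=\beta J$, $x=e^{-2K}$ and $\varepsilon=2K\Delta$. The condition $T<T_c$ reads $x<x_c=\sqrt2-1$. The surface tension, stiffness and magnetisation of the pure model are~\cite{Ons,FFW,Yang}
\begin{align}
\tau=2K+\ln\tanh K\,,\qquad \kappa=\sinh\tau\,,\qquad m=(1-\sinh^{-4}2K)^{1/8}\,.
\end{align}
Following Ref.~\cite{KO} we measure the wall by the row magnetisation and define the structure factor by
\begin{align}\label{eq:A}
\dw(h)=\sum_{l=-H}^{H-1}\sigma_{lh}\,,\qquad
\mathcal F(p)=\frac1H\sum_{h=0}^{H-1}e^{2\pi iph/H}\dw(h)\,,\qquad
A(p,H,K,\Delta)=\E\langle|\mathcal F(p)|^2\rangle\,.
\end{align}

We also need the wall as a curve. The dual strip has vertices $z=(l,h)$ with $1\le h\le H$. We identify each bond with the dual edge crossing it. The broken bonds have odd degree only at $u=(0,1)$ and $v=(0,H)$. Start at $u$, inspect the not yet inspected edges at the current vertex in a fixed order, follow the first broken one, and stop on reaching $v$. The resulting walk is the wall $\gamma$, and $|\gamma|$ is the number of vertices it visits.

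Let $X(h)$ be the horizontal position of the first visit to row $h$, with $X(0)=0$. Let $w$ be the largest distance between two vertices of $\gamma$ in a common row. The rescaled wall is the linear interpolation of
\begin{align}
Y(t)=X(tH)/N\,,\qquad N=\sqrt{H/\kappa}\,.
\end{align}
A function of $(t,y)$ is evaluated at a vertex or edge through $t=h/H$ and $y=l/N$.

\emph{Continuum polymer.} Let $B$ be a standard Brownian bridge on $[0,1]$, with average $\langle\cdot\rangle_B$, and let $p_k$ be the joint density of $B_{t_1},\dots,B_{t_k}$ at $y_1,\dots,y_k$. Let $W$ be white noise on $[0,1]\times\mathbb R$. For a functional $F$ of the path put
\begin{align}\label{eq:chaos}
\mathcal Z_s(F)=\sum_{k\ge0}\frac{s^{k/4}}{k!}\int p_k\,\langle F\mid B_{t_1}=y_1,\dots,B_{t_k}=y_k\rangle_B\;dW^{\otimes k}\,.
\end{align}
Almost surely $\mathcal Z_s(1)>0$, and $\langle F\rangle_s=\mathcal Z_s(F)/\mathcal Z_s(1)$ is the continuum directed random polymer of length $s$, rescaled diffusively to unit length~\cite{AKQ2}. Orthogonality of the terms in Eq.~\eqref{eq:chaos} gives the standard identities
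\begin{align}
\E\big[\mathcal Z_s(F)\,e^{W(\varphi)-\|\varphi\|_2^2/2}\big]&=\big\langle F\,e^{s^{1/4}\int\varphi(t,B_t)dt}\big\rangle_B\,,\label{eq:first}\\
\E\,\mathcal Z_s(F)^2&=\big\langle F(B)F(B')\,e^{\sqrt s\,I(B,B')}\big\rangle_B\,.\label{eq:second}
\end{align}
Here $I=\int_0^1\delta(B_t-B'_t)dt$ is the intersection local time of two independent bridges. It has all exponential moments. It is the $L^2$ sum of $\int\varphi_n(t,B_t)dt\int\varphi_n(t,B'_t)dt$ over an orthonormal basis $(\varphi_n)$ of $L^2([0,1]\times\mathbb R)$, which we choose continuous and compactly supported. With $\hat B(p)=\int_0^1e^{2\pi ipt}B_t\,dt$ we define
\begin{align}
S_p(s)=\E\langle|\hat B(p)|^2\rangle_s\,.
\end{align}

\emph{Main result.} Define
\begin{align}\label{eq:Lc}
L_c=\frac{1}{\kappa\,\varepsilon^4\coth^42K}=\frac{\tanh^52K}{(2K\Delta)^4\,(\sinh2K-1)}\,.
\end{align}
Fix any $T<T_c$, and let $H\to\infty$ and $\Delta\to0$ such that $H/L_c\to s\in[0,\infty)$. Then $\E\langle w\rangle/N\to0$, and
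\begin{align}\label{eq:main1}
\langle F(Y)\rangle\to\langle F\rangle_s\,,\qquad G/\E G\to\mathcal Z_s(1)
\end{align}
in distribution over the disorder, jointly for any finite set of bounded continuous $F$ on $C[0,1]$. Moreover, for every fixed integer $p\ge1$,
\begin{align}\label{eq:main2}
\frac{A(p,H,K,\Delta)}{H}\to\frac{4m^2}{\kappa}\,S_p(s)\,.
\end{align}

The next two sections prove these statements. Throughout, $H$ is large and $\varepsilon^4\le C/H$. Positive constants $c,C$ may change between formulas but do not depend on $H$, $\Delta$ or $\gamma$.

\section{Expansion of the Wall Weights}\label{sec:3}
The idea is to sum out all bulk fluctuations exactly and to compare the resulting weight of a wall with its weight in a well-chosen pure model.

\emph{Details of the expansion.} Give each edge the weight $x_e=xe^{-\varepsilon\omega_e}$. Let $Z(D)$ be the total weight of the even subgraphs of an edge set $D$, and let $D_0$ be the whole strip. If $\bar\gamma$ is the set of edges inspected while tracing $\gamma$, the remaining broken bonds form an arbitrary even subgraph of $D_0\setminus\bar\gamma$. The probability of $\gamma$ is therefore $q(\gamma)/G$, where
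\begin{align}\label{eq:q}
q(\gamma)=\frac{Z(D_0\setminus\bar\gamma)}{Z(D_0)}\prod_{e\in\gamma}x_e\,,\qquad \sum_\gamma q(\gamma)=G\,.
\end{align}
By duality $G$ is the two-point function of a high-temperature Ising model with $\tanh K_e^*=x_e$.

The weights obey a well-known chain bound~\cite{Aiz,PV}. Let $g(z)$ be the dual two-point function in the plane for a uniform weight that is at least $\sup_ex_e$ and below $x_c$. It decays exponentially~\cite{KLM}. With $z_0=u$ and $z_{k+1}=v$,
\begin{align}\label{eq:chain}
\sum_{\gamma\text{ first visits }z_1,\dots,z_k\text{ in this order}}q(\gamma)\le\prod_{i=0}^kg(z_{i+1}-z_i)\,.
\end{align}
Indeed, cut $\gamma$ at these visits. Then $q$ factorises into weights of the form~\eqref{eq:q}, each in the graph from which the previously inspected edges are removed. The sum over the last piece is a two-point function in a subgraph, which is at most $g$ by Griffiths' inequality. Now repeat with the preceding pieces. The case $k=1$ also shows that no probability is lost when the width is sent to infinity.

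For directed edges $j,j'$ let $U_{jj'}=e^{i\theta/2}$ if $j'$ continues $j$ with turning angle $\theta\in\{0,\pm\pi/2\}$, and $U_{jj'}=0$ otherwise. Let $\mathsf x$ be the diagonal matrix of the weights, set to zero on absent edges. The Kac--Ward formula and its boundary version read~\cite{KW,KLM,Lis}
\begin{align}\label{eq:KW}
Z^2=\det(1-\mathsf xU)\,,\qquad G=M_{uv}\,,\qquad M=U(1-\mathsf xU)^{-1}\,.
\end{align}
As indices, $u$ and $v$ denote the upward edges entering the strip at $u$ and leaving it at $v$. The second identity follows from the first by adding an outer edge from $v$ to $u$ and taking the term linear in its weight.

At each vertex $U$ acts as a $4\times4$ circulant matrix with eigenvalues $1\pm\sqrt2$, so $\|U\|=1/x_c$~\cite{KLM}. The Neumann series for $M$ thus converges geometrically, and its $n$th term only involves walks of $n$ steps. Hence
\begin{align}\label{eq:local}
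|M_{jj'}|\le Ce^{-c|j-j'|}\,,\qquad |M_{jj'}-M'_{jj'}|\le Ce^{-c|j-j'|-c\dist(j,D)}
\end{align}
if the weights defining $M$ and $M'$ differ only on $D$.

Write $x_e=x_0(1+\xi_e)$, where the uniform reference weight $x_0$ is chosen below. A subscript $0$ refers to the pure model with weight $x_0$, and from now on $M$ and $g$ are taken at $x_0$. Switching on $\xi$ changes $\ln Z$ by $-\sum_n\tr(x_0\xi M)^n/2n$. We apply this to the numerator and denominator of Eq.~\eqref{eq:q} and subtract using Eq.~\eqref{eq:local}. For small $\sup_e|\xi_e|$ this gives the absolutely convergent series
\begin{align}
V_\gamma:=\ln\frac{q(\gamma)}{q_0(\gamma)}&=\sum_{n\ge1}\sum_{e_1,\dots,e_n}v_\gamma(e_1,\dots,e_n)\,\xi_{e_1}\cdots\xi_{e_n}\,,\label{eq:V}\\
|v_\gamma(e_1,\dots,e_n)|&\le C^n\rho_\gamma(e_1)\,e^{-c\sum_i|e_{i+1}-e_i|}\,,\qquad\rho_\gamma(e)=\sum_{z\in\gamma}e^{-c|e-z|}\,.\label{eq:v}
\end{align}

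For a finite non-zero multi-index $\alpha$ we call $b^\alpha=\partial_\xi^\alpha e^{V_\gamma}|_{\xi=0}$ a local response of the wall. We write $b^\alpha_z$ for its translate by $z$, which is zero if the pattern does not fit in the strip. The linear response to one edge is $a_e=v_\gamma(e)$. Equations~\eqref{eq:q} and~\eqref{eq:v} give
\begin{align}\label{eq:b}
|b^\alpha_z|\le C_\alpha\rho_\gamma(z)\,,\qquad\langle b^\alpha\rangle_0=\partial^\alpha_\xi G|_{\xi=0}/G_0\,.
\end{align}

\emph{Effective medium.} The terms of order $\varepsilon^2$ in $\ln\E e^{V_\gamma}$ add up to order $\varepsilon^2H$, which diverges. We remove them by the choice of $x_0$, as in the coherent potential method~\cite{Sov}. Both the numerator and the denominator in Eq.~\eqref{eq:q} are affine in each weight. If only $\xi_e$ is non-zero we therefore have exactly
\begin{align}\label{eq:one}
e^{V_\gamma}=1+a_e\frac{\xi_e}{1+\nu_e\xi_e}\,,
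\end{align}
where $\nu_e$ is the probability that $e$ is broken in the pure strip without a wall. Crucially, $\nu_e$ does not depend on $\gamma$. By Eqs.~\eqref{eq:KW} and~\eqref{eq:local} it approaches its value $\nu(x_0)$ in the plane exponentially fast away from the boundary. We choose $x_0$ such that
\begin{align}\label{eq:cpa}
\E\frac{\xi_e}{1+\nu(x_0)\xi_e}=0\,.
\end{align}
A solution exists because the left side is continuous in $x_0$ and changes sign between the extreme values of $x_e$. In particular $\xi_e=O(\varepsilon)$. With $\mu_n=\E\xi_e^n$, Eq.~\eqref{eq:cpa} gives $\mu_1=\nu\mu_2+O(\varepsilon^3)$, and hence
\begin{align}\label{eq:mu}
x_0=x+O(\varepsilon^2)\,,\qquad\mu_1=\nu\varepsilon^2+O(\varepsilon^3)\,,\qquad\mu_2=\varepsilon^2+O(\varepsilon^3)\,.
\end{align}
In the rest of this section $\tau$ and $\kappa$ are evaluated at $x_0$. All estimates are uniform for $x_0$ near $x$.

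\emph{Propagator.} We Fourier transform $M$ in $l$. Let $\psi^\uparrow_h$ and $\psi^\downarrow_h$ be the amplitudes entering row $h$ from below and from above. Summing the geometric series of horizontal runs within the row gives
\begin{align}
\psi^\uparrow_{h+1}=x_0(\mathsf t\psi^\uparrow_h+\mathsf r\psi^\downarrow_h)\,,\quad
\psi^\downarrow_{h-1}=x_0(\mathsf t\psi^\downarrow_h-\mathsf r\psi^\uparrow_h)\,,\quad
(\mathsf t,\mathsf r)=\frac{(1-x_0^2,\;2x_0\sin k)}{1+x_0^2-2x_0\cos k}\,.
\end{align}
Thus $\Psi_h=(\psi^\uparrow_h,\psi^\downarrow_{h-1})$ obeys $\Psi_{h+1}=\mathsf T\Psi_h$ with
\begin{align}
\mathsf T=\frac1{1-x_0^2}\begin{pmatrix}x_0(1+x_0^2+2x_0\cos k)&2x_0\sin k\\2x_0\sin k&(1+x_0^2-2x_0\cos k)/x_0\end{pmatrix}.
\end{align}
The eigenvalues are $e^{\pm E(k)}$, where $\cosh E=\cosh\tau+1-\cos k$. So $E=\tau+k^2/2\kappa+O(k^4)$, and $E\ge\tau+ck^2$ on $[-\pi,\pi]$.

The eigenvector for $e^{-E}$ equals $\mathbf e=(1,0)$ at $k=0,\pm\pi$. At other $k$ it is not orthogonal to $\mathbf e$, because the off-diagonal entry is non-zero. Consequently, uniformly in $n\ge0$,
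\begin{align}\label{eq:Tn}
\mathsf T^{-n}\mathbf e=e^{nE}[\mathbf e+O(k)]\,,\qquad(\mathsf T^{-n})_{11}\ge ce^{nE}\,.
\end{align}

A source edge $j$ that ends in row $h_0$ adds a vector $\zeta(k)$ to the recursion at that row. This vector is smooth in $k$ and depends only on the direction of $j$. With the boundary conditions $\psi^\uparrow_1=\psi^\downarrow_H=0$, the solution for $h>h_0$ is
\begin{align}
\Psi_h=\mathsf T^{-(H+1-h)}\mathbf e\;\frac{\mathbf e\cdot\mathsf T^{-h_0}\zeta}{(\mathsf T^{-H})_{11}}\,.
\end{align}
The amplitude on any edge leaving row $h$ is a smooth linear function of $\Psi_h$. Suppose that $j'$ starts $n\ge2$ rows above $j$ and $l$ columns to its right. By Eq.~\eqref{eq:Tn} the Fourier transform of $M_{jj'}$ is $e^{-nE}[\eta_j\eta'_{j'}+O(k)]$, where $\eta$ and $\eta'$ depend only on the directions of the edges. Integrating over $k$ gives
\begin{align}\label{eq:llt}
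\tilde M_{jj'}:=e^{\tau n}M_{jj'}=\eta_j\eta'_{j'}\sqrt{\frac{\kappa}{2\pi n}}\,e^{-\kappa l^2/2n}+O(1/n)\,.
\end{align}
We use the same definition of $\tilde M$ for $n<2$. By Eq.~\eqref{eq:local} all its entries are bounded, and they decay exponentially for negative $n$.

In particular, the two-point function $G^{(n)}(l)$ across a pure strip of $n$ rows has Fourier transform $1/[x_0(\mathsf T^{-n})_{11}]$. This yields
\begin{align}\label{eq:G0}
G_0\ge cH^{-1/2}e^{-\tau H}\,,\qquad G^{(n)}(l)\le Cn^{-1/2}e^{-\tau n}\,,\qquad\sum_le^{\theta l}G^{(n)}(l)\le Ce^{-\tau n+C\theta^2n}\,.
\end{align}
The last bound holds for $|\theta|\le c$ and follows by continuation to $k=i\theta$.

These bounds carry over to $g$ by Lieb's inequality~\cite{Lieb}. It states that if a vertex set $S$ separates $z$ from $z'$, then $\langle\sigma_z\sigma_{z'}\rangle\le\sum_{y\in S}\langle\sigma_z\sigma_y\rangle'\langle\sigma_y\sigma_{z'}\rangle$, where the prime restricts the model to $S$ and the side containing $z$. Applying it to the dual model with $S$ equal to row $h$ and then to row $0$ gives $g(\cdot,h)\le g(\cdot,0)*G^{(|h|+1)}*g(\cdot,0)$. Taking $\theta=\pm c/\sqrt n$ in Eq.~\eqref{eq:G0}, we find for $\bar g(l,h)=e^{\tau|h|}g(l,h)$ and all $r\ge0$ that
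\begin{align}\label{eq:g}
\bar g(l,h)\le C(1+|h|)^{-1/2}\,,\qquad\sum_l|l|^r\,\bar g(l,h)\le C_r(1+|h|)^{r/2}\,.
\end{align}

\emph{Moment bounds.} One of the $k+1$ steps in Eq.~\eqref{eq:chain} rises by at least $(H-1)/(k+1)$. We bound this long step by the first estimate in Eq.~\eqref{eq:g}, which cancels the factor $\sqrt H$ from $1/G_0$. The other steps can then be summed freely, those before it anchored at $u$ and those after it at $v$. For any $\rho\ge0$ and $0\le\mu\le\tau H$ this gives
\begin{align}\label{eq:mom}
\Big\langle\Big(\sum_{z\in\gamma}\rho(z)\Big)^k\Big\rangle_0\le Ce^\mu k!\,(k+1)^{3/2}\Lambda^k\,,\qquad
\Lambda=\sup_{z'}\sum_z\rho(z)\,\bar g(z-z')\,e^{-\mu|h-h'|/H}\,.
\end{align}
The damping factor can be inserted because the absolute heights of the steps add up to at least $H-1$. Hence $\langle\exp(\lambda\sum_{z\in\gamma}\rho(z))\rangle_0\le Ce^\mu$ whenever $\lambda\Lambda\le\frac12$. We use this three times.

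First, for $\rho=1$ we have $\Lambda\le CH/\mu$. Taking $\mu$ large gives
\begin{align}\label{eq:length}
\langle e^{\lambda|\gamma|/H}\rangle_0\le C_\lambda\quad\text{for every }\lambda\,.
\end{align}

Second, let $n_h=\sum_{z'\in\gamma}e^{-c|h'-h|}$ count the visits near row $h$. Here $\Lambda\le C$ with $\mu=0$, so $n_h$ has a uniformly bounded exponential moment. The event $\Omega_R=\{\sum_{h=1}^Hn_h^3\le RH\}$ therefore has probability at least $1-C/R$.

Third, consider the overlap $Q=\sum_{z\in\gamma,z'\in\gamma'}e^{-c|z-z'|}$ of two independent walls, for any fixed $c>0$. For given $\gamma'\in\Omega_R$, H\"older's inequality gives
\begin{align}
\Lambda\le C\sup_{h'}\sum_h\frac{n_h(\gamma')\,e^{-\mu|h-h'|/H}}{(1+|h-h'|)^{1/2}}\le C(RH)^{1/3}(H/\mu)^{1/6}\,.
\end{align}
Taking $\mu$ large we obtain
\begin{align}\label{eq:Q}
\langle 1_{\gamma'\in\Omega_R}\,e^{\lambda Q/\sqrt H}\rangle_0\le C_{\lambda,R}\quad\text{for every }\lambda,R\,.
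\end{align}

The same long-step argument bounds the probability $\Pi(z,z')$ that the pure wall visits both $z$ and $z'$. For rows $h\le h'$,
\begin{align}\label{eq:Pi}
\sum_{l,l'}|l-l'|^r\,\Pi\le C_r(1+h'-h)^{r/2}\,,\quad
\sum_{l,l'}(l^2+l'^2)\,\Pi\le CH\,,\quad
\Pi\le\frac{C\sqrt H}{\sqrt{h(1+h'-h)(H+1-h')}}\,.
\end{align}
If the long step is the middle one, the first bound uses $|l-l'|\le|l|+|l'|$ and $h'-h\ge cH$. The last bound uses the first estimate in Eq.~\eqref{eq:g} for all three steps.

\emph{Local responses.} There are constants $\chi_\alpha$ such that
\begin{align}\label{eq:resp}
N^k\big\langle b^{\alpha_1}_{z_1}\cdots b^{\alpha_k}_{z_k}\big\rangle_0\to\chi_{\alpha_1}\cdots\chi_{\alpha_k}\,p_k\,,
\end{align}
locally uniformly in the rescaled positions with $0<t_1<\dots<t_k<1$.

To prove this, note that by Eq.~\eqref{eq:v} the product differs by $O(e^{-cH})$ from the response to the union of the $k$ patterns. By Eq.~\eqref{eq:b} we must thus differentiate $M_{uv}$. The result is a finite sum of products $x_0^n\tilde M_{uj_1}\tilde M_{j_1j_2}\cdots\tilde M_{j_nv}/\tilde M_{uv}$ over all orderings and orientations of the differentiated edges. Any ordering that steps from a higher pattern to a lower one is $O(e^{-cH})$. The other orderings complete the patterns one by one from the bottom up. Their steps within a pattern converge to the values in the plane by Eq.~\eqref{eq:local}. Their $k+1$ remaining steps factorise by Eq.~\eqref{eq:llt}. The factor $\eta_u\eta'_v$ cancels against the denominator and the Gaussians combine to $N^{-k}p_k$. What is left is one constant for each pattern, which proves Eq.~\eqref{eq:resp}.

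For a single edge this constant is the limit of $x_0\sum_j\eta'_j\eta_j$, summed over the two orientations. The same expression is the logarithmic derivative of the $k=0$ amplitude across the strip when we rescale the weights of all horizontal translates of that edge. At $k=0$ we have $\mathsf r=0$. The amplitude is then a product, with a factor $x_0$ for each layer of vertical edges and $(1+x_0)/(1-x_0)$ for each row of horizontal edges. Therefore
\begin{align}\label{eq:chi}
\chi_{\rm ver}=1\,,\qquad\chi_{\rm hor}=\frac{2x}{1-x^2}=\frac1{\sinh2K}\,,\qquad|\chi|^2:=\chi_{\rm ver}^2+\chi_{\rm hor}^2=\coth^22K\,.
\end{align}

For $k=1,2$, Eq.~\eqref{eq:resp} also holds in $L^1$ and $L^2$ of the rescaled variables. Take $k=2$, the other case being simpler. By Eq.~\eqref{eq:b} the left side is bounded by $N^2\Pi$ convolved with a fixed exponentially decaying lattice kernel. By Eq.~\eqref{eq:Pi}, at fixed times $t<t'$ the function $N^2\Pi$ has integral at most $C$. At most $C/R^2$ of this comes from $|y|+|y'|>R$. Its supremum is at most $C[t(t'-t)(1-t')]^{-1/2}$, which is integrable in the times. So the region outside a large compact subset of $\{0<t<t'<1\}\times\mathbb R^2$ contributes arbitrarily little to both norms.

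\section{Results}\label{sec:4}
\emph{In the absence of disorder.} The first bound in Eq.~\eqref{eq:Pi} with $h=h'$ gives $\langle w^r\rangle_0\le C_rH$ for all $r$, so all moments of $w/N$ tend to zero. For $h\ne h'$ it is Kolmogorov's criterion. Hence $Y$ is tight and $\sup|Y|$ has bounded moments.

By the $L^1$ convergence in Eq.~\eqref{eq:resp}, the sum of $b^\alpha_z/H$ over $t_1\le h/H\le t_2$ tends to $\chi_\alpha(t_2-t_1)$ in mean square. By Eq.~\eqref{eq:b} the responses are exponentially concentrated near $\gamma$ and have total absolute value at most $C|\gamma|$. We split $[0,1]$ into short intervals, on which $Y$ is nearly constant by tightness. For every continuous compactly supported $\varphi$ this gives
\begin{align}\label{eq:lln}
\frac1H\sum_z\varphi(z)\,b^\alpha_z-\chi_\alpha\int_0^1\varphi(t,Y_t)\,dt\to0\quad\text{in probability.}
\end{align}
By Eq.~\eqref{eq:length} all moments tend to zero too. Now take products of such sums for vertical edges, with test functions supported at disjoint times. Equation~\eqref{eq:resp} shows that every limit of $Y$ has the densities $p_k$. Thus $Y\to B$. This recovers the invariance principle of Ref.~\cite{GI}, here with a varying reference weight.

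For two independent pure walls with responses $a_e$ and $a'_e$ we claim that, in distribution,
\begin{align}\label{eq:overlap}
\Big(Y,\;Y',\;\frac NH\sum_ea_ea'_e\Big)\to\big(B,\;B',\;|\chi|^2I(B,B')\big)\,.
\end{align}
Regard $Na_e$ as a step function $\mathbf a$ on $[0,1]\times\mathbb R$ with two components, one for each type of edge. The third entry is the $L^2$ inner product $(\mathbf a,\mathbf a')$. Let $P_n$ project each component on $\varphi_1,\dots,\varphi_n$. By Eq.~\eqref{eq:lln}, $(\mathbf a,P_n\mathbf a')$ converges jointly with $Y,Y'$ to $|\chi|^2$ times the $n$th partial sum for $I$. By independence the remainder has second moment
\begin{align}
\big\|(1-P_n)\langle\mathbf a\otimes\mathbf a\rangle_0(1-P_n)\big\|_{\rm HS}^2\,.
\end{align}
The kernel $\langle\mathbf a\otimes\mathbf a\rangle_0$ converges in Hilbert--Schmidt norm by the $L^2$ version of Eq.~\eqref{eq:resp}. So this moment vanishes as $H\to\infty$ and then $n\to\infty$, which proves the claim.

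\emph{Introducing disorder.} We average $e^{V_\gamma}$ by a cumulant expansion, as Parekh~\cite{Par} does for directed paths. We use the following bound~\cite[Ch.~9]{FMN}. Consider $r$ bounded functions of independent random variables, and join two of them if they share a variable. Their joint cumulant is at most $2^{r-1}$ times the product of their suprema times the number of spanning trees of this graph.

Apply this to the monomials in Eq.~\eqref{eq:V}, first with $|\xi_e|$ replaced by a small fixed $\delta$. Give a monomial of degree $n$ the extra factor $ne^n$, and set aside half of the exponential decay in Eq.~\eqref{eq:v}. The monomials containing a given edge then still sum to at most $C\delta$. There are $(r-2)!/\prod_i(d_i-1)!$ trees with degrees $d_i$, and a monomial of degree $n$ offers at most $n$ edges to each of its children. Summing from the leaves, with $\sum_dn^{d-1}/(d-1)!=e^n$, bounds the $r$th term of the cumulant series by $(C\delta)^r\sum_e\rho_\gamma(e)$.

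The series for $f(\gamma)=\ln\E e^{V_\gamma}$ therefore converges absolutely. Since actually $|\xi_e|\le C\varepsilon$, its terms of total degree at least $d$ in $\xi$ sum to $O(\varepsilon^d|\gamma|)$. The decay we set aside makes each term exponentially small in the diameter of its set of edges.

The same argument applies to a sum $V+V'$ of two such series, with bounded profiles $\rho,\rho'$ and linear coefficients $a,a'$. The terms involving both series give
\begin{align}\label{eq:mixed}
\ln\frac{\E e^{V+V'}}{\E e^V\,\E e^{V'}}=\Var(\xi)\sum_ea_ea'_e+O\Big(\varepsilon^3\sum_{e,e'}\rho(e)\rho'(e')e^{-c|e-e'|}\Big)\,.
\end{align}
For two walls the error is $O(\varepsilon^3Q)$.

We next show that there is a constant $f_\infty$ such that, for the pure wall,
\begin{align}\label{eq:f}
f(\gamma)\to f_\infty\text{ in probability}\,,\qquad\langle e^{\lambda|f|}\rangle_0\le C_\lambda\text{ for every }\lambda\,.
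\end{align}
Group the terms of $f$ by the set of edges that occur in them. By Eq.~\eqref{eq:mu} each edge that occurs costs at least a factor $\varepsilon^2$. So terms of degree at most four with three or more edges sum to $O(\varepsilon^6|\gamma|)$, while all terms of higher degree sum to $O(\varepsilon^5|\gamma|)$.

The terms with the single edge $e$ sum to $\ln(1+u_e)$, where $1+u_e$ is the average of Eq.~\eqref{eq:one}. By Eq.~\eqref{eq:cpa} we have $|u_e|\le C\varepsilon^2|a_e||\nu_e-\nu|$. Hence $\sum_e|u_e|\le C\varepsilon^2(n_1+n_H)$.

The terms with exactly two edges sum to $O(\varepsilon^4|\gamma|)$, and pairs at distance greater than $r$ contribute $O(e^{-cr}\varepsilon^4|\gamma|)$. Altogether $|f|\le C|\gamma|/H+C\varepsilon^2(n_1+n_H)$, which gives the moment bound in Eq.~\eqref{eq:f}.

A given pair contributes exactly
\begin{align}
\ln\frac{1+u_e+u_{e'}+u_{ee'}}{(1+u_e)(1+u_{e'})}\,,\qquad
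u_{ee'}=\sum_{i,j\ge1}\frac{\mu_i\mu_j}{i!\,j!}\,\partial_{\xi_e}^i\partial_{\xi_{e'}}^je^{V_\gamma}\big|_{\xi=0}\,.
\end{align}
This logarithm equals $u_{ee'}+O(|u_eu_{e'}|+\varepsilon^2|u_{ee'}|)$, and only $i,j\le2$ contribute at order $\varepsilon^4$. Up to vanishing errors, the pairs within distance $r$ thus give $\varepsilon^4H$ times a fixed finite combination of the averages $H^{-1}\sum_zb^\alpha_z$. These converge to constants, as shown above. Letting $r\to\infty$ completes the proof of Eq.~\eqref{eq:f}.

\emph{Convergence of the wall.} Put
\begin{align}
Z_H(F)=\langle F\,e^{V_\gamma-f_\infty}\rangle_0\,,\qquad Z_H^R(F)=Z_H(F1_{\Omega_R})\,.
\end{align}
Then $\langle F\rangle=Z_H(F)/Z_H(1)$, and $G/\E G=(1+o(1))Z_H(1)$ by Eq.~\eqref{eq:f}. It suffices to treat bounded continuous $F(Y)\ge0$. We identify the limit by its response to shifts of the noise, an idea from the theory of Gaussian multiplicative chaos~\cite{Sha,QRV}.

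By Eqs.~\eqref{eq:Lc} and~\eqref{eq:chi},
\begin{align}\label{eq:origin}
\varepsilon^2|\chi|^2H/N=\sqrt{H/L_c}\to\sqrt s\,.
\end{align}
This identity is the origin of the Larkin length. By Eqs.~\eqref{eq:overlap}, \eqref{eq:mixed} and~\eqref{eq:f}, the quantity $\E e^{V_\gamma+V_{\gamma'}-2f_\infty}$ converges in distribution to $e^{\sqrt sI}$, jointly with the two walls. On $\Omega_R\times\Omega_R$ it is uniformly integrable by Eqs.~\eqref{eq:Q} and~\eqref{eq:f}. Using Eq.~\eqref{eq:second},
\begin{align}\label{eq:L2}
\limsup\E\,Z_H^R(F)^2\le\E\,\mathcal Z_s(F)^2\,.
\end{align}

For $s>0$ and continuous compactly supported $\varphi$ define
\begin{align}
W_H(\varphi)=\frac1{\varepsilon|\chi|\sqrt{HN}}\sum_e\chi_e\,\varphi(e)\,(\xi_e-\mu_1)\,.
\end{align}
This sum of small independent terms converges to $W(\varphi)$, together with its exponential moments. Its coefficients are $O(H^{-1/2})$. So Eq.~\eqref{eq:mixed} with $V'=W_H(\varphi)$ has a main term of size $O(|\gamma|/H)$ and an error smaller by a factor $\varepsilon$. By Eqs.~\eqref{eq:lln} and~\eqref{eq:origin} the main term approaches $s^{1/4}\int\varphi(t,Y_t)dt$. Equations~\eqref{eq:length} and~\eqref{eq:f} give uniform integrability, and therefore
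\begin{align}\label{eq:shift}
\E\big[Z_H(F)e^{W_H(\varphi)-\|\varphi\|_2^2/2}\big]\to\big\langle Fe^{s^{1/4}\int\varphi(t,B_t)dt}\big\rangle_B\,.
\end{align}
By the Cauchy--Schwarz inequality, walls outside $\Omega_R$ contribute at most $C_\varphi R^{-1/2}$ to the left side. Together with Eq.~\eqref{eq:L2} this makes $Z_H(F)e^{W_H(\varphi)}$ uniformly integrable.

Let $(Z^*,W)$ be any subsequential limit of $Z_H(F)$ and $(W_H(\varphi_n))_n$. Fatou's lemma and Eq.~\eqref{eq:L2}, with $R\to\infty$, give $\E Z^{*2}\le\E\mathcal Z_s(F)^2$. The variables $e^{W(\varphi)}$, with $\varphi$ in the span of the $\varphi_n$, span a dense subspace of $L^2(W)$. Comparing Eqs.~\eqref{eq:first} and~\eqref{eq:shift} thus gives $\E[Z^*\mid W]=\mathcal Z_s(F)$. Hence
\begin{align}
\E\big(Z^*-\mathcal Z_s(F)\big)^2=\E Z^{*2}-\E\mathcal Z_s(F)^2\le0\,.
\end{align}
The noise is the same for every $F$, so the convergence is joint. For $s=0$ the limit is deterministic and the argument only needs $\varphi=0$. This proves Eq.~\eqref{eq:main1}.

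\emph{Disorder averages.} To average unbounded observables we must control samples with a very small $Z_H(1)$. We adapt an argument used for directed polymers~\cite{CH,MF}. Fix $R$ so large that $Z'=Z_H^R(1)$ has mean at least $\frac12$. Let $r_e(\omega)$ be the thermal average of $\varepsilon\rho_\gamma(e)$ conditioned on $\Omega_R$. Equations~\eqref{eq:Q}, \eqref{eq:mixed} and~\eqref{eq:f} bound both $\E Z'^2$ and $\E[Z'^2\sum_er_e^2]$. By the Paley--Zygmund and Markov inequalities, the event $\mathcal A=\{Z'\ge\frac14,\ \sum_er_e^2\le C\}$ has probability at least $c$.

Equation~\eqref{eq:v} gives $|\partial_{\xi_e}V_\gamma|\le C\rho_\gamma(e)$. By Jensen's inequality, any two samples therefore satisfy
\begin{align}
\ln Z'(\omega')\ge\ln Z'(\omega)-C\sum_{e:\,\omega_e\ne\omega'_e}r_e(\omega)\,.
\end{align}
Let $\mathcal B=\{Z'\le e^{-\lambda}/4\}$, and let $d(\omega)=\sup_{\|r\|_2\le1}\inf_{\omega'\in\mathcal B}\sum_{\omega_e\ne\omega'_e}r_e$ be the convex distance to $\mathcal B$. We have just shown that $d\ge c\lambda$ on $\mathcal A$.

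Talagrand's inequality~\cite{Tal} states that $\mathbb P(\mathcal B)\,\mathbb P(d\ge t)\le e^{-t^2/4}$ for any finite product measure. We apply it conditionally on the disorder outside a growing box. The conditional probabilities of $\mathcal A$ and $\mathcal B$ tend to the unconditional ones by the zero--one law. Thus $\mathbb P(\mathcal B)\le Ce^{-c\lambda^2}$, and all negative moments of $Z_H(1)\ge Z'$ are bounded. For any $\Phi(\gamma)\ge0$ it follows that
\begin{align}\label{eq:transfer}
\E\langle\Phi\rangle\le\big[\E Z_H(\Phi^2)\big]^{1/2}\big[\E Z_H(1)^{-1}\big]^{1/2}\le C\langle\Phi^4\rangle_0^{1/4}\,.
\end{align}
So the moments of $w/N$ vanish, and those of $\sup|Y|$ and $|\gamma|/H$ stay bounded, in the disordered model too.

\emph{Structure factor.} It remains to relate $\dw$ to $Y$. Write $\sigma_i=\sigma^\gamma_i\sigma'_i$, where $\sigma^\gamma$ is the configuration whose only broken bonds are those of $\gamma$. Given $\gamma$, the spins $\sigma'$ have plus boundary conditions and zero weights on $\bar\gamma$.

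The mean of $\sigma'_i$ is the factor by which $Z$ changes when the weights change sign along a cut from $i$ to the boundary. By Eq.~\eqref{eq:KW} its logarithm is a sum over closed walks that wind an odd number of times around $i$~\cite{KLM}. Walks of $n$ steps stay within distance $n$ of $i$, and by the norm bound they contribute at most $Cn^2e^{-cn}$. The same representation holds for a product of two spins. Let $m_i(\omega)$ be the magnetisation of the plus phase in the disordered plane. We obtain three facts, uniformly in $\omega$ and $\gamma$:
\begin{enumerate}
\item The conditional covariances of $\sigma'$ decay exponentially.
\item The conditional mean of $\sigma'_i$ differs from $m_i$ by a term exponentially small in the distance from $i$ to $\gamma$ and to the boundary.
\item The field $m_i$ is stationary, its disorder covariances decay exponentially, and $\sup_i|m_i-m|\to0$ as $\Delta\to0$.
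\end{enumerate}

We estimate errors in mean square under $\E\langle\cdot\rangle$. The mode $\mathcal F(p)$ is $1/H$ times a sum of $2H^2$ spins with phases. By the first two facts, replacing $\sigma'_i$ by $m_i$ changes it by $O(1)$. Next write $\sigma^\gamma=\sigma^{\rm flat}+(\sigma^\gamma-\sigma^{\rm flat})$, where $\sigma^{\rm flat}$ has a straight wall. The flat part sums to zero in each row, so by the third fact it contributes $O(1)$. The other part is supported on $|l|\le N\sup|Y|+w$, so replacing $m_i$ by $m$ in it costs $o(N)$. Its sum over row $h$ is $2X(h)+O(w)$ unless the wall leaves the window $|l|\le H$, an event that is negligible by the moment bounds. Therefore
\begin{align}
\E\Big\langle\Big|\mathcal F(p)/N-2m\int_0^1e^{2\pi ipt}Y_t\,dt\Big|^2\Big\rangle\to0\,.
\end{align}
Equation~\eqref{eq:main2} now follows from Eq.~\eqref{eq:main1} and the bounded moments of $\sup|Y|$. This completes the proof of the main result.

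\emph{Scaling function.} The covariance of $\hat B(p)$ with $B_t$ is $c_p(t)=(e^{2\pi ipt}-1)/(2\pi p)^2$, so $S_p(0)=(2\pi p)^{-2}$.

Let $F$ be the real or imaginary part of $\hat B(p)$. Weighting the bridge with $e^{\lambda F}$ shifts it by a deterministic function, and such a shift preserves the law of $W$. This is the statistical tilt symmetry~\cite{SVBO}. It gives $\E\ln\langle e^{\lambda F}\rangle_s=\lambda^2\langle F^2\rangle_B/2$. The mean thermal variance is therefore independent of $s$, and
\begin{align}
S_p(s)=(2\pi p)^{-2}+\E\big|\langle\hat B(p)\rangle_s\big|^2\,.
\end{align}

As $s\to0$, the variable $s^{-1/4}\mathcal Z_s(\hat B(p))$ tends in $L^4$ to the $k=1$ integral in Eq.~\eqref{eq:chaos}, by hypercontractivity. Also $1/\mathcal Z_s(1)\to1$ in $L^4$, since the lower tail bound above is uniform for $s\le1$. The conditional mean of $\hat B(p)$ given $B_t=y$ is $yc_p(t)/[t(1-t)]$. The coefficient of $\sqrt s$ in $S_p$ is thus
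\begin{align}
\int_0^1\frac{|c_p(t)|^2}{t^2(1-t)^2}\int y^2p_1(t,y)^2\,dy\,dt=\frac1{\sqrt\pi(2\pi p)^4}\int_0^1\frac{\sin^2\pi pt}{[t(1-t)]^{3/2}}\,dt\,.
\end{align}
After integrating by parts and substituting $2t-1=\cos\theta$, the last integral becomes $2\pi^2p\,|J_1(\pi p)|$, with $J_1$ the Bessel function. Hence
\begin{align}\label{eq:small}
S_p(s)=\frac1{(2\pi p)^2}\left[1+\frac{|J_1(\pi p)|}{2\sqrt\pi\,p}\sqrt s+o(\sqrt s)\right].
\end{align}
For $p=1$ the coefficient of $\sqrt s$ in the bracket is about $0.080$.

For large $s$ we use the theorem of Das and Zhu~\cite{DZ}, whose hypothesis was proved by Wu~\cite{Wu}. In our normalisation it states that the disorder-averaged law of the polymer, multiplied by $s^{-1/6}$, converges to that of $2^{1/3}\Gamma$. Here $\Gamma$ is the geodesic of the directed landscape that starts and ends at $0$ and has unit duration. If we first take the limit~\eqref{eq:main1} and then let $s\to\infty$, we therefore have in distribution
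\begin{align}\label{eq:large}
\frac{X(tH)}{aH^{2/3}}\to\Gamma(t)\,,\qquad a=\left(\frac{8K^2\Delta^2\coth^22K}{\sinh\tau}\right)^{1/3}.
\end{align}
This gives $\zeta_{\rm RB}=2/3$ with its amplitude. Likewise, $\ln\mathcal Z_s(1)$ is, up to a constant, the narrow-wedge solution of the Kardar--Parisi--Zhang equation at time $s$, whose distribution is known~\cite{ACQ}. By Eq.~\eqref{eq:main1} it describes the sample-to-sample fluctuations of the wall free energy throughout the crossover.

\section{Discussion and Conclusion}\label{sec:5}
We have shown that at weak disorder the RBIM wall is a continuum directed random polymer for all $T<T_c$. Overhangs and bulk excitations enter only through the stiffness $\kappa$, the magnetisation $m$ and the disorder strength $(2K\Delta\coth2K)^2$. Structure factors at different heights, temperatures and bond distributions collapse onto the functions $S_p(H/L_c)$ without fit parameters.

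Equation~\eqref{eq:Lc} answers the question of Ref.~\cite{KO} in this limit. The Larkin length decreases with both $\Delta$ and $K$, as observed there. It is proportional to $\Delta^{-4}$, as elastic theory predicts~\cite{NSV,ALG}. Its coefficient diverges as $1/(T_c-T)$ near the critical point, and at low temperature $L_c\approx2e^{-2K}/(2K\Delta)^4$. Any other convention for locating the crossover on $S_p$ multiplies $L_c$ by a pure number.

Without disorder, Eq.~\eqref{eq:main2} gives $A\sim m^2\csc^2(\pi p/H)/(\kappa H)$. The interpolation formula of Ref.~\cite{KO} tends to $\csc^2(\pi p/H)/(4\kappa H)$. The factor $4$ is a normalisation, since $\dw$ changes by $2$ when the wall moves one site. The factor $m^2$, which one also expects from the exact profile~\cite{AR}, accounts for pockets of reversed spins. It equals about $0.83$ at $K=0.5$.

The result has three limitations. First, the ends of our wall are pinned, whereas Ref.~\cite{KO} uses a periodic wall. The constants in $L_c$ are bulk quantities, but $S_p$ refers to pinned ends. Second, $\Delta\to0$ is taken at fixed temperature. At $K=2$ and $\Delta=0.15$, where Ref.~\cite{KO} quotes a fitted Larkin length, Eq.~\eqref{eq:Lc} gives less than one lattice spacing, so those data lie outside the asymptotic regime. A point such as $K=1$, $\Delta=0.1$, with $L_c\approx200$, is better suited to a test with the weighed-loop algorithm or with exact sampling~\cite{TM}. We have performed no simulations. Third, Eq.~\eqref{eq:large} is an iterated limit. A proof of $\zeta_{\rm RB}=2/3$ at fixed $\Delta>0$ remains open.

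\end{document}
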